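\documentclass[11pt,letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,lmodern,mathtools,microtype,url}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{theo*}{Theorem}

\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cons}[theo]{Construction}
\newtheorem{nota}[theo]{Notation}
\newtheorem{exam}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\Ih}{\mathrm{I}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\PaB}{\mathrm{PaB}}
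\newcommand{\cH}{\mathcal{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\colim}{colim}

\title{Integer points of the Grothendieck-Teichmüller group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the binomial Grothendieck-Teichmüller group has uncountably many integer points, and that a dense set of elements of $\Gal(\Qb/\Q^{\ab})$ give such points. Together with the recently announced proof of the Deligne-Drinfeld conjecture, our method describes the points of this group over every binomial ring. As an application, the little $2$-disks operad in spectra has uncountably many homotopy automorphisms.
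\end{abstract}

\maketitle

This paper is about the symmetries of the little $2$-disks operad $D_2$ in integral homotopy theory. Drinfeld encoded the symmetries of the tower of braid groups as pairs $(\lambda,f)$, with $\lambda$ a scalar and $f$ an element of the free group $F$ on two letters, subject to three equations which are recalled in Section \ref{section : GT}. He observed that these equations have almost no solutions.

\begin{theo*}[{\cite[Proposition 4.1]{drinfeld}}]
The only solutions of Drinfeld's equations in $\{\pm1\}\times F$ are $(1,1)$ and $(-1,1)$.
\end{theo*}

Many solutions appear once $F$ is replaced by its Malcev completion or by its pro-$p$ completion. They form the rational and the pro-$p$ Grothendieck-Teichmüller groups, and the latter receives a homomorphism $\rho_p$ from $\Gal(\Qb/\Q)$. Horel used his model of integral homotopy types by binomial rings to assemble these groups into a single object.

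\begin{theo*}[{\cite[Section 9]{horelbinomial}}]
The automorphisms of the binomial homotopy type of $D_2$ define a functor $\GT$ from binomial rings to groups, with a character $\chi:\GT(R)\to R^\times$. Its values at $\Q$ and at $\Z_p$ are the rational and the pro-$p$ Grothendieck-Teichmüller groups.
\end{theo*}

The value at $\Z$ is left undetermined in that paper. An element of $\GT(\Z)$ is a rational solution of Drinfeld's equations that has no denominator at any prime and in any weight. Drinfeld's construction of rational solutions gives no such control, and an element of the Galois group gives, a priori, unrelated solutions for the different primes. It would be reasonable to expect that $\GT(\Z)=\{\pm1\}$. We prove that the opposite is true.

\begin{theo*}
The group $\GT(\Z)$ has the cardinality of the continuum and contains a free group of infinite rank. For every binomial ring $R$, the character $\chi:\GT(R)\to R^\times$ is surjective.
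\end{theo*}

The integer points that we find come from Galois theory. Let us call $\sigma\in\Gal(\Qb/\Q)$ \emph{integral} if there is an element $g$ of $\GT(\Z)$ such that $\rho_p(\sigma)=g$ for all primes $p$. For such a $\sigma$, the coefficients of the Magnus expansion of $f_\sigma$ are rational integers which do not depend on $p$. Complex conjugation is the obvious example.

\begin{theo*}
The integral elements of $\Gal(\Qb/\Q^{\ab})$ form a dense subgroup. Its image $\Gamma$ in $\GT(\Z)$ is the limit of a tower of finitely generated torsion-free nilpotent groups $\Gamma_n$. The profinite completion of $\Gamma_n$ is the image of $\Gal(\Qb/\Q^{\ab})$ under the product of the $\rho_p$, truncated at weight $n$. For each odd $m\geq3$, one of the coefficients of $f$ defines a homomorphism $\Gamma\to\Z$ whose cokernel has order $2\,|K_{2m-2}(\Z)|$.
\end{theo*}

So the Galois group that acts on the pro-nilpotent fundamental group of $\mathbf{P}^1-\{0,1,\infty\}$ has a canonical form over $\Z$, just as the fundamental group itself does.

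These two theorems only use published results. A proof of the Deligne-Drinfeld conjecture has been announced in the preprint \cite{openai}. With this additional input, which is used for nothing else, we obtain the structure of the whole functor $\GT$. Let $d_n$ be the dimension in weight $n$ of the free Lie algebra with one generator in each weight $3,5,7,\ldots$

\begin{theo*}
Assume the main theorem of \cite{openai}. There is a bijection
\[\GT(R)\cong R^\times\times\prod_{n\geq3}R^{d_n}\]
which is natural in the binomial ring $R$. The kernel of $\chi$ on $\GT(\Z)$ is the limit of a tower of finitely generated torsion-free nilpotent groups, and the kernel of $\chi$ on $\GT(R)$ is the limit of their Hall $R$-completions. In particular, the first kernel is dense in the product of the kernels of $\chi$ on the groups $\GT(\Z_p)$.
\end{theo*}

Integer points act on objects that have not been completed in any way. The group $\pi_0\Aut(D_2)$ has order $2$ by \cite{horelprofinite}, but the situation changes after stabilization.

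\begin{theo*}
The group $\GT(\Z)$ acts on the operad in spectra $\Sigma^\infty_+D_2$ and on the dg-operad $C_*(D_2;\Z)$. It injects into the group of homotopy classes of automorphisms of each of them.
\end{theo*}

The proofs have two steps. The first is a local-global principle for pro-unipotent groups over binomial rings (Theorem \ref{theo : local global}). It produces integer points from compact subgroups of the $p$-adic points that are large enough, \emph{uniformly in $p$}. The second is to show that the Galois images have this property (Theorem \ref{theo : Galois structure}). The uniformity comes from the finiteness of the even $K$-groups of $\Z$.

\subsection*{Related work}

The description of integral homotopy types by binomial rings was also obtained by Kubrak, Shuklin and Zakharov \cite{ksz} and by Antieau \cite{antieau}. We do not know of any earlier construction of an element of $\GT(\Z)$ other than $(\pm1,1)$.

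Our results have an abelian precedent. Adams and Clarke \cite{adamsclarke} showed that complex $K$-theory has uncountably many stable operations, although $\psi^{1}$ and $\psi^{-1}$ are the only stable Adams operations. Sprang and Naumann \cite{sprangnaumann} found uncountably many $E_\infty$-orientations of $KO$ by solving the Kummer congruences at all primes at once.

The arithmetic input is not ours. Integral structures on the Galois action were studied by Deligne \cite{deligne} and Ihara \cite{iharaarithmetic}. For a fixed prime, the rational structure of the Galois image is known from the work of Hain and Matsumoto \cite{hainmatsumoto} and Brown \cite{brown}, and its integral structure is studied by Sharifi \cite{sharifi}. The weight argument of Lemma \ref{lemm : weights} goes back to Ihara \cite{iharatate}. Theorem \ref{theo : Galois structure} combines these ideas and may not surprise the experts, although we have not found it stated. What is new here is the passage from it to integer points and to arbitrary binomial rings.

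\subsection*{Conventions}

Rings are commutative and unital, and $R_\Q$ stands for $R\otimes\Q$. The lower central series of a group is written $\gamma_1\supset\gamma_2\supset\cdots$. The free group $F$ has generators $x$ and $y$. We identify $\gamma_nF/\gamma_{n+1}F$ with the part $\Lie_n$ of degree $n$ of the free Lie ring on $\sX$ and $\sY$. The pure braid group is denoted $P_n$. If a group is equipped with a character $\chi$, a superscript $u$ indicates the kernel of $\chi$. ``Almost all'' means all but finitely many.

We take $D_2$ without nullary operations. Allowing one leads to the same equations, see \cite[Chapter I.11]{fresse}. References to \cite{horelbinomial} follow the numbering of its first arXiv version.

\section{Binomial rings and Hall completions}

A torsion-free ring $R$ is \emph{binomial} if it is stable under the operations $a\mapsto\binom{a}{n}$ of $R_\Q$. The rings $\Z_p$, the subrings of $\Q$ and the $\Q$-algebras are binomial. The free binomial ring on a set of variables is the ring of numerical (that is, integer-valued) polynomials, and the inclusion of binomial rings into rings has a left adjoint \cite[Section 1]{horelbinomial}.

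\begin{nota}
For $R$ a binomial ring and $p$ a prime, $S_p(R)$ is the set of ring homomorphisms $R\to\Z_p$, with the topology of pointwise convergence. It is a profinite set, possibly empty. An element $\xi$ of $S_p(R)$ extends to a homomorphism $R_\Q\to\Q_p$ which we also call $\xi$.
\end{nota}

\begin{lemm}\label{lemm : points}
Let $R$ be a binomial ring.
\begin{enumerate}
\item Evaluation identifies $R/p^k$ with the ring of continuous maps $S_p(R)\to\Z/p^k$, and $R[1/p]/R$ with the group of continuous maps $S_p(R)\to\Q_p/\Z_p$.
\item An element $a$ of $R_\Q$ lies in $R$ if and only if $\xi(a)\in\Z_p$ for all $p$ and all $\xi\in S_p(R)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The product $a(a-1)\cdots(a-p+1)$ is divisible by $p$ and is congruent to $a^p-a$. So the identity $a^p=a$ holds in $R/p$. By Stone duality, $R/p$ is the ring of continuous $\F_p$-valued functions on the profinite set $S=\Hom(R,\F_p)$.

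The $p$-adic completion of $R$ and the ring of continuous maps $S\to\Z_p$ are both $p$-complete and $p$-torsion free, and they have the same perfect reduction modulo $p$. Homomorphisms between rings of this kind correspond bijectively to homomorphisms between their reductions \cite[II.5]{serre}. It follows that these two rings are isomorphic, and that $S_p(R)\to S$ is a bijection, hence a homeomorphism. This gives the first half of (1), and the second half follows by taking the colimit over $k$.

For (2), write $a=b/N$ with $b\in R$ and apply (1) to each prime power dividing $N$.
\end{proof}

\begin{cons}[Hall \cite{hall}]
Let $N$ be a finitely generated torsion-free nilpotent group. Choose a central series with infinite cyclic quotients and lifts $a_1,\ldots,a_h$ of their generators. Each element of $N$ is uniquely of the form $a_1^{t_1}\cdots a_h^{t_h}$, and we call the $t_i$ its Malcev coordinates. Products, powers and homomorphisms are given by numerical polynomials in these coordinates. Letting the $t_i$ vary in a binomial ring $R$ defines a group $N^R$, the \emph{Hall completion}, which is functorial in $N$ and in $R$. The group $N^{\Z_p}$ is the pro-$p$ completion of $N$. On $\Q$-algebras, $R\mapsto N^R$ is the Malcev unipotent group of $N$. The group $N^R$ is the subgroup of $N^{R_\Q}$ consisting of the elements whose coordinates are in $R$.

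The groups $F$ and $P_n$ have torsion-free lower central quotients \cite{falkrandell}. For $\pi$ one of them, we put $\pi^R=\lim_k(\pi/\gamma_k\pi)^R$, and we write $\gamma_k\pi^R$ for the kernel of the projection to $(\pi/\gamma_k\pi)^R$. Two elements $a,b$ of $\pi^R$ determine a homomorphism $F^R\to\pi^R$ which sends $x$ to $a$ and $y$ to $b$ and commutes with powers by elements of $R$. It is written $f\mapsto f(a,b)$.
\end{cons}

\section{The group $\GT(R)$}\label{section : GT}

We first introduce an ambient group in which Drinfeld's equations will be imposed.

\begin{cons}
Let $\Ih(R)$ be the set of pairs $g=(\lambda,f)$ with $\lambda\in R^\times$ and $f\in\gamma_2F^R$. Such a pair defines an endomorphism $\varphi_g$ of $F^R$ by
\[\varphi_g(x)=x^\lambda,\qquad\varphi_g(y)=f^{-1}y^\lambda f.\]
It acts on $\gamma_nF^R/\gamma_{n+1}F^R=\Lie_n\otimes R$ as multiplication by $\lambda^n$, so it is an automorphism. The formula
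\[(\lambda,f)\cdot(\lambda',f')=(\lambda\lambda',\,f\,\varphi_{(\lambda,f)}(f'))\]
makes $\Ih(R)$ into a group, with a character $\chi(\lambda,f)=\lambda$.

For $n\geq2$, let $\Ih^{(n)}(R)$ be the subgroup of pairs $(1,f)$ with $f\in\gamma_nF^R$. For $n\geq1$, we put $\Ih_n(R)=\Ih(R)/\Ih^{(n+1)}(R)$. An element of this quotient is the data of $\lambda$ and of the class of $f$ modulo $\gamma_{n+1}$. In particular $\Ih^{(2)}=\Ih^u$ and $\Ih_1(R)=R^\times$. The restriction of $\Ih$ to $\Q$-algebras is a pro-algebraic group $\Ih_\Q$.

We embed $F^R$ in $R_\Q\langle\!\langle\sX,\sY\rangle\!\rangle$ by $x\mapsto e^{\sX}$ and $y\mapsto e^{\sY}$. For $m\geq2$, we denote by $c_m(\lambda,f)\in R_\Q$ the coefficient of $\sX^{m-1}\sY$ in $f$.
\end{cons}

\begin{lemm}\label{lemm : ambient}
\begin{enumerate}
\item We have $\Ih^{(n)}(R)/\Ih^{(n+1)}(R)=\Lie_n\otimes R$, and $g\in\Ih(R)$ acts on this group by conjugation as multiplication by $\chi(g)^n$.
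\item We have $[\Ih^{(a)},\Ih^{(b)}]\subset\Ih^{(a+b)}$. The induced bracket is the $R$-bilinear extension of a Lie bracket $\{-,-\}$ on $\bigoplus_{n\geq2}\Lie_n$.
\item We have $c_m(gg')=c_m(g)+\chi(g)^mc_m(g')$. The function $c_m$ vanishes on $\Ih^{(m+1)}$. It induces a linear form on $\Lie_m$ which takes integer values and vanishes on all brackets $\{v,w\}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $h\in\Ih^{(a)}(R)$ have leading term $v\in\Lie_a\otimes R$, and let $D_v$ be the derivation with $D_v(\sX)=0$ and $D_v(\sY)=[\sY,v]$. If $f\in\gamma_bF^R$ has leading term $w$, then $f^{-1}\varphi_h(f)$ lies in $\gamma_{a+b}F^R$ and its class is $D_v(w)$. Claims (1) and (2) follow from this and from the formula for the product, with $\{v,w\}=[v,w]+D_v(w)-D_w(v)$.

For (3), we compute modulo the words that contain $\sY$ at least twice. An element of $\gamma_2F^R$ is then equal to $1$ plus a series which is linear in $\sY$, and $\varphi_g$ multiplies both variables by $\chi(g)$. This gives the formula for $c_m(gg')$. In particular $c_m$ is a homomorphism on $\Ih^u$, so it kills commutators. The remaining assertions hold because the image of an element of $\gamma_nF^R$ is $1$, plus its class in $\Lie_n\otimes R$, plus terms of higher degree.
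\end{proof}

A unit $\lambda$ of a binomial ring is congruent to $1$ modulo $2$, since $R/2$ is Boolean. So we may put $\mu=(\lambda-1)/2$. With $z=(xy)^{-1}$, and with $x_{ij}$ the standard generators of $P_4$, Drinfeld's equations are
\begin{align}
&f(x,y)f(y,x)=1,\label{eq : I}\\
&f(z,x)z^{\mu}f(y,z)y^{\mu}f(x,y)x^{\mu}=1,\label{eq : II}\\
&f(x_{12},x_{23}x_{24})f(x_{13}x_{23},x_{34})=f(x_{23},x_{34})f(x_{12}x_{13},x_{24}x_{34})f(x_{12},x_{23}).\label{eq : III}
\end{align}
On $\Q$-algebras they define a closed subgroup $\GT_\Q$ of $\Ih_\Q$ \cite{drinfeld}.

\begin{prop}\label{prop : equations}
For every binomial ring $R$, the group $\GT(R)$ of \cite[Construction 9.3]{horelbinomial} is naturally isomorphic to the subgroup of $\Ih(R)$ defined by \eqref{eq : I}, \eqref{eq : II} and \eqref{eq : III}. Consequently
\[\GT(R)=\Ih(R)\cap\GT_\Q(R_\Q).\]
\end{prop}

The first assertion is proved in Appendix \ref{section : comparison}. The second one follows because $F^R$ and $P_4^R$ inject into $F^{R_\Q}$ and $P_4^{R_\Q}$.

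\section{A local-global principle}\label{section : local global}

In this section, $G$ is a closed subgroup of $\Ih_\Q$ on which $\chi$ is surjective. We write $G_n$ for its image in $\Ih_n$, so that $G=\lim_nG_n$ and $G_1=\mathbb{G}_m$. For $n\geq2$, the kernel of $G_n\to G_{n-1}$ is a linear subspace $V_n$ of $\Lie_n\otimes\Q$, and we put $\Lambda_n=V_n\cap\Lie_n$. Torsors under vector groups over affine schemes are trivial, so we have an exact sequence
\begin{equation}\label{eq : rational}
0\to V_n\otimes A\to G_n(A)\to G_{n-1}(A)\to1
\end{equation}
for every $\Q$-algebra $A$. We call $V=\bigoplus_nV_n$, with the bracket $\{-,-\}$, the \emph{graded Lie algebra} of $G$.

Let $H_p$ be a closed subgroup of $\Ih(\Z_p)$ contained in $G(\Q_p)$. We denote by $H_{p,n}$ its image in $\Ih_n(\Z_p)$ and by $L_{p,n}$ the kernel of $H_{p,n}\to H_{p,n-1}$. This kernel is the image of $H_p\cap\Ih^{(n)}(\Z_p)$, and it is a $\Z_p$-submodule of $\Lambda_n\otimes\Z_p$.

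\begin{defi}\label{defi : integral structure}
An \emph{integral structure} on $G$ is the choice of such a subgroup $H_p$ for each prime $p$, subject to the following conditions.
\begin{enumerate}
\item For all $p$, we have $\chi(H_p)=\Z_p^\times$.
\item For all $p$ and all $n\geq2$, the module $L_{p,n}$ spans $V_n\otimes\Q_p$.
\item For each $n\geq 2$, we have $L_{p,n}=\Lambda_n\otimes\Z_p$ for almost all $p$.
\end{enumerate}
\end{defi}

The finite set of exceptions in (3) is allowed to grow with $n$. Conditions (2) and (3) say that there is a lattice $L_n\subset\Lambda_n$ of finite index with $L_n\otimes\Z_p=L_{p,n}$ for all $p$.

\begin{cons}\label{cons : functor}
Given an integral structure and a binomial ring $R$, we put
\[\cH_n(R)=\{g\in G_n(R_\Q)\;|\;\xi(g)\in H_{p,n}\text{ for all $p$ and all }\xi\in S_p(R)\}\]
and $\cH(R)=\lim_n\cH_n(R)$. Since $H_p$ is closed, $\cH(R)$ consists of the elements $g$ of $G(R_\Q)$ such that $\xi(g)\in H_p$ for all $p$ and $\xi$. It is a subgroup of $\Ih(R)$ by Lemma \ref{lemm : points}.

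A $\Q$-algebra $A$ has no homomorphism to any $\Z_p$, so $\cH(A)=G(A)$. The identity is the only homomorphism from $\Z_p$ to a ring $\Z_q$, so $\cH(\Z_p)=H_p$ and $\cH_n(\Z_p)=H_{p,n}$.
\end{cons}

\begin{theo}\label{theo : local global}
Let $R$ be a binomial ring. Then $\cH_1(R)=R^\times$, and the sequence
\[0\to L_n\otimes R\to\cH_n(R)\to\cH_{n-1}(R)\to1\]
is exact for all $n\geq2$. Moreover, there is a bijection
\[\cH(R)\cong R^\times\times\prod_{n\geq2}L_n\otimes R\]
which is natural in $R$ and whose first component is $\chi$.
\end{theo}

\begin{proof}
The first assertion follows from Lemma \ref{lemm : points}(2) applied to $\lambda$ and $\lambda^{-1}$. The kernel of $\cH_n(R)\to\cH_{n-1}(R)$ consists of the elements $v$ of $L_n\otimes R_\Q$ such that $\xi(v)\in L_n\otimes\Z_p$ for all $p$ and $\xi$. By the same lemma, it is $L_n\otimes R$.

We now prove surjectivity. Let $g\in\cH_{n-1}(R)$. Using \eqref{eq : rational}, we lift it to $\tilde g\in G_n(R_\Q)$. For $\xi\in S_p(R)$, choose $h\in H_{p,n}$ lying over $\xi(g)$. The element $h^{-1}\xi(\tilde g)$ belongs to $V_n\otimes\Q_p$, and its class
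\[\delta_p(\xi)\in(V_n\otimes\Q_p)/L_{p,n}=L_n\otimes\Q_p/\Z_p\]
does not depend on $h$. It vanishes if and only if $\xi(\tilde g)\in H_{p,n}$. We make two observations.

First, $\delta_p$ is continuous. Indeed, the pairs $(\xi,h)$ as above form a compact space which surjects onto $S_p(R)$, and the class of $h^{-1}\xi(\tilde g)$ is a continuous function on this space.

Second, $\delta_p=0$ for almost all $p$. Indeed, $\chi(\tilde g)$ is a unit of $R$ and $\tilde g$ has finitely many Malcev coordinates, so $\tilde g\in\Ih_n(R[1/N])$ for some integer $N\geq1$. If $p$ does not divide $N$, then $\xi(\tilde g)\in\Ih_n(\Z_p)$ for all $\xi\in S_p(R)$, and therefore
\[h^{-1}\xi(\tilde g)\in(V_n\otimes\Q_p)\cap(\Lie_n\otimes\Z_p)=\Lambda_n\otimes\Z_p.\]
By condition (3) of Definition \ref{defi : integral structure}, this group is $L_{p,n}$ for almost all $p$.

By Lemma \ref{lemm : points}(1), the function $\delta_p$ is represented by an element $v_p$ of $L_n\otimes R[1/p]$. We take $v_p=0$ when $\delta_p=0$ and we put $v=\sum_pv_p$. For $\xi\in S_p(R)$ and $q\neq p$, we have $\xi(v_q)\in L_{p,n}$. So the class of $\xi(v)$ is $\delta_p(\xi)$. Viewing $v$ as an element of $G_n(R_\Q)$, we conclude that $\tilde gv^{-1}$ is an element of $\cH_n(R)$ lifting $g$.

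It remains to construct the bijection. The functor $\cH_1$ is represented by the binomial ring generated by $\Z[\lambda^{\pm1}]$. Assume that $\cH_{n-1}$ is represented by a binomial ring $O$. We have just shown that the universal element of $\cH_{n-1}(O)$ lifts to $\cH_n(O)$. By the Yoneda lemma, such a lift is a natural set-theoretic section $s$ of $\cH_n\to\cH_{n-1}$. Then $(g,v)\mapsto s(g)v$ is a natural bijection
\[\cH_{n-1}(R)\times(L_n\otimes R)\to\cH_n(R).\]
In particular, $\cH_n$ is represented by the binomial ring obtained from $O$ by freely adjoining a basis of the dual of $L_n$. We conclude by induction and by passing to the limit.
\end{proof}

\begin{prop}\label{prop : tower}
Put $\Gamma=\cH(\Z)^u$ and $\Gamma_n=\cH_n(\Z)^u$.
\begin{enumerate}
\item The groups $\Gamma_n$ are finitely generated, torsion-free and nilpotent. They form a tower of surjections whose limit is $\Gamma$.
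\item For every binomial ring $R$, the group $\cH_n(R)^u$ is the Hall completion $\Gamma_n^R$.
\item The profinite completion of $\Gamma_n$ is $\prod_pH_{p,n}^u$, and $\Gamma$ is dense in $\prod_pH_p^u$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{theo : local global} and Lemma \ref{lemm : ambient}(1), the group $\Gamma_n$ is a central extension of $\Gamma_{n-1}$ by $L_n$, and $\Gamma_1$ is trivial. This proves (1).

Let $a_1,\ldots,a_h\in\Gamma_n$ be lifts of bases of $L_2,\ldots,L_n$. For $t\in R$, the power $a_i^t$ is defined in the unipotent group $G_n(R_\Q)^u$. It lies in $\cH_n(R)$ because the pro-$p$ group $H_{p,n}^u$ is stable under powers by elements of $\Z_p$. By the exact sequences of Theorem \ref{theo : local global}, each element of $\cH_n(R)^u$ is uniquely of the form $a_1^{t_1}\cdots a_h^{t_h}$ with $t_i\in R$. In these coordinates the group law is natural in $R$. It is therefore given by numerical polynomials, which are determined by the case $R=\Z$. This proves (2).

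Taking $R=\Z_p$, we find that $H_{p,n}^u$ is the pro-$p$ completion of $\Gamma_n$. The profinite completion of a finitely generated nilpotent group is the product of its pro-$p$ completions. Since $\Gamma$ surjects onto each $\Gamma_n$, this proves (3).
\end{proof}

\begin{rem}
The uniformity in $p$ cannot be dispensed with. Consider the group of solutions in $R$ of the infinite system of linear equations $t=p\,t_p$, with one equation for each prime $p$. For $R=\Q$ it is $\Q$, and for $R=\Z_p$ it is the open subgroup $p\Z_p$ of $\Z_p$. For $R=\Z$ it is zero.
\end{rem}

\section{The image of the Galois group}

In this section, we show that the images of the Galois group form an integral structure. We begin by stating the results that we take from the literature.

\begin{theo}[{\cite{iharaprofinite,deligne,drinfeld,iharaembedding}}]\label{theo : rho}
The action of $\Gal(\Qb/\Q)$ on the pro-$p$ fundamental groupoid of $\mathbf{P}^1-\{0,1,\infty\}$, with its tangential base points, defines a continuous homomorphism
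\[\rho_p:\Gal(\Qb/\Q)\to\GT(\Z_p).\]
It is unramified outside $p$, and $\chi\circ\rho_p$ is the $p$-adic cyclotomic character.
\end{theo}

\begin{theo}[Deligne-Goncharov \cite{delignegoncharov}, Brown \cite{brown}]\label{theo : motivic}
There is a closed subgroup $G^{\mot}$ of $\Ih_\Q$, on which $\chi$ is surjective, with the following properties.
\begin{enumerate}
\item For every prime $p$, the image of $\rho_p$ is contained in $G^{\mot}(\Q_p)$.
\item The graded Lie algebra of $G^{\mot}$ is free on one generator in each odd degree $m\geq3$.
\end{enumerate}
\end{theo}

The group $G^{\mot}$ is the Tannakian group of the mixed Tate motives over $\Z$ for the Betti fiber functor, acting on the motivic fundamental groupoid of $\mathbf{P}^1-\{0,1,\infty\}$. Property (1) is the comparison of the Betti and $p$-adic realizations. Brown's theorem says that the action is faithful, which gives (2).

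Fix a compatible system of primitive $p^n$-th roots of unity $\zeta_n$ and an odd integer $m\geq3$. The \emph{Soulé character}
\[\kappa_m:\Gal(\Qb/\Q(\mu_{p^\infty}))\to\Z_p\]
is the homomorphism whose reduction modulo $p^n$ is the Kummer character of
\[\varepsilon_{m,n}=\prod_{0<a<p^n,\ p\nmid a}(1-\zeta_n^a)^{a^{m-1}}.\]
That is, $\sigma$ multiplies any $p^n$-th root of $\varepsilon_{m,n}$ by $\zeta_n^{\kappa_m(\sigma)}$.

\begin{theo}[{\cite[Section 6]{iharaicm}, \cite{nakamurawojtkowiak}}]\label{theo : formula}
For every prime $p$, every odd $m\geq3$ and every $\sigma$ fixing $\mu_{p^\infty}$, we have
\[c_m(\rho_p(\sigma))=\pm\frac{\kappa_m(\sigma)}{(m-1)!\,(p^{m-1}-1)},\]
where the sign does not depend on $\sigma$.
\end{theo}

For $m\geq3$ odd, the group $K_{2m-2}(\Z)$ is finite by the theorems of Quillen and Borel, and its order is odd \cite[VI.10]{weibel}. We put
\[N_m=2\,|K_{2m-2}(\Z)|.\]

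\begin{prop}\label{prop : Soule}
For every prime $p$ and every odd $m\geq3$, the image of $\kappa_m$ is $N_m\Z_p$.
\end{prop}

\begin{proof}
Assume first that $p$ is odd. The character $\kappa_m$ is the restriction of Soulé's cyclotomic element in $H^1(\Z[1/p],\Z_p(m))$. This module is free of rank one, and the cyclotomic element generates a submodule whose index is the order of the finite group $H^2(\Z[1/p],\Z_p(m))$, see \cite[Section 6]{blochkato} and \cite[Section 5]{kurihara}. The latter group is isomorphic to $K_{2m-2}(\Z)\otimes\Z_p$ by \cite[Theorem VI.8.2]{weibel}.

So it suffices to show that a generator of $H^1(\Z[1/p],\Z_p(m))$ restricts to a surjective homomorphism. Its reduction in $H^1(\Z[1/p],\Z/p(m))$ is non-zero. The kernel of the restriction to $\Q(\mu_{p^\infty})$ is $H^1(\Z_p^\times,\Z/p(m))$, which vanishes because the central element $-1$ acts as multiplication by $-1$.

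Now let $p=2$. We have $\varepsilon_{m,2}=(1-i)(1+i)^{3^{m-1}}$ and $3^{m-1}\equiv1$ modulo $4$. So $\varepsilon_{m,2}$ is equal to $2$ up to a fourth power. The field $\Q(\mu_{2^\infty})$ contains $\sqrt2$. It does not contain $\sqrt[4]{2}$, since it is abelian over $\Q$. The image of $\kappa_m$ modulo $4$ is therefore $2\Z/4\Z$, and the image of $\kappa_m$ is $2\Z_2$.
\end{proof}

\begin{rem}
The existence of integer points uses less than this. We only need that $\kappa_m$ is non-zero for all $p$, and surjective for almost all $p$ when $m$ is fixed. For odd $p$, these two facts also follow from Soulé's theorems, see \cite{ichimurasakaguchi,souleperfect}.
\end{rem}

From now on, we use the notations of Section \ref{section : local global} with $G=G^{\mot}$ and $H_p=\rho_p(\Gal(\Qb/\Q))$.

\begin{lemm}\label{lemm : weights}
Let $m\geq3$ be odd. The group $c_m(L_{p,m})$ is non-zero for every $p$. It is equal to $\Z_p$ if $p>m$ and $p$ does not divide $N_m$.
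\end{lemm}

\begin{proof}
For $2\leq k\leq m$, let $J_k$ be the image of $H_p\cap\Ih^{(k)}(\Z_p)$ under the continuous homomorphism $c_m$. These groups form a decreasing sequence and $J_m=c_m(L_{p,m})$. By Theorem \ref{theo : formula} and Proposition \ref{prop : Soule}, we have
\[J_2=\frac{N_m}{(m-1)!}\Z_p.\]

Choose $w\in\Z_p^\times$ of infinite order whose reduction generates $\F_p^\times$, and choose $g\in H_p$ with $\chi(g)=w$. Let $h\in H_p\cap\Ih^{(k)}(\Z_p)$ with $k<m$. By Lemma \ref{lemm : ambient}, the element $ghg^{-1}h^{-w^k}$ lies in $H_p\cap\Ih^{(k+1)}(\Z_p)$, and $c_m$ takes the value $(w^m-w^k)c_m(h)$ on it. It follows that
\[\prod_{k=2}^{m-1}(w^{m-k}-1)\cdot J_2\subset J_m\subset J_2.\]
The product on the left is non-zero, and it is a unit if $p>m$.
\end{proof}

\begin{theo}\label{theo : Galois structure}
The groups $H_p=\rho_p(\Gal(\Qb/\Q))$ form an integral structure on $G^{\mot}$.
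\end{theo}

\begin{proof}
Condition (1) of Definition \ref{defi : integral structure} is the surjectivity of the cyclotomic character. We prove (2) and (3) by induction on $n$.

Let $E_n\subset\Lambda_n$ be the subgroup generated by the brackets $\{\Lambda_a,\Lambda_b\}$ with $a+b=n$. By Lemma \ref{lemm : ambient}(2), we have $\{L_{p,a},L_{p,b}\}\subset L_{p,n}$. So the induction hypothesis implies that the span of $L_{p,n}$ contains $E_n\otimes\Q_p$ for all $p$, and that $L_{p,n}$ contains $E_n\otimes\Z_p$ for almost all $p$.

If $n$ is even, then $E_n$ has finite index in $\Lambda_n$ by Theorem \ref{theo : motivic}, and both conditions follow.

If $n$ is odd, the same theorem gives an element $s$ of $\Lambda_n$ such that $E_n+\Z s$ has finite index in $\Lambda_n$. The linear form $c_n$ vanishes on $E_n$, and it does not vanish on $L_{p,n}$ by Lemma \ref{lemm : weights}. Hence $L_{p,n}$ spans $V_n\otimes\Q_p$, which is (2). For almost all $p$, we have
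\[E_n\otimes\Z_p\subset L_{p,n}\subset\Lambda_n\otimes\Z_p=E_n\otimes\Z_p+\Z_ps,\]
and $L_{p,n}$ contains an element $t$ with $c_n(t)=1$. Write $t=e+bs$ with $e\in E_n\otimes\Z_p$ and $b\in\Z_p$. Then $b\,c_n(s)=1$, and $c_n(s)$ is an integer, so $b$ is a unit. Therefore $s\in L_{p,n}$ and $L_{p,n}=\Lambda_n\otimes\Z_p$, which is (3).
\end{proof}

\section{Main theorem}

It follows from Theorem \ref{theo : Galois structure} and \eqref{eq : rational}, by induction on $n$, that $H_{p,n}$ is Zariski dense in $G^{\mot}_n$ over $\Q_p$. Since $H_p\subset\GT(\Z_p)$, we recover the known inclusion $G^{\mot}\subset\GT_\Q$.

\begin{nota}
We denote by $\GT^{\Gal}$ the functor attached by Construction \ref{cons : functor} to the integral structure of Theorem \ref{theo : Galois structure}. We also put
\[\GT^{\mot}(R)=\Ih(R)\cap G^{\mot}(R_\Q).\]
By Proposition \ref{prop : equations}, we have inclusions $\GT^{\Gal}(R)\subset\GT^{\mot}(R)\subset\GT(R)$.
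\end{nota}

\begin{theo}\label{theo : main}
The conclusions of Theorem \ref{theo : local global} and Proposition \ref{prop : tower} hold for $\GT^{\Gal}$ and for $\GT^{\mot}$, in both cases with lattices of rank $d_n$. In particular:
\begin{enumerate}
\item For every binomial ring $R$, the character $\chi:\GT(R)\to R^\times$ is surjective.
\item The group $\GT(\Z)=\GT(\Z)^u\rtimes\{\pm1\}$ has the cardinality of the continuum.
\item The group $\GT(\Z)^u$ contains a free group of infinite rank.
\end{enumerate}
\end{theo}

\begin{proof}
The case of $\GT^{\Gal}$ is Theorem \ref{theo : Galois structure}. The closed subgroups $\Ih(\Z_p)\cap G^{\mot}(\Q_p)$ contain the groups $H_p$, so they also form an integral structure on $G^{\mot}$. The corresponding functor is $\GT^{\mot}$ by Lemma \ref{lemm : points}(2). The ranks are given by Theorem \ref{theo : motivic}.

Claim (1) follows from the bijection of Theorem \ref{theo : local global} for $\GT^{\Gal}$. This bijection also shows that $\GT^{\Gal}(\Z)$ has the cardinality of the continuum, because infinitely many of the $d_n$ are non-zero. The larger group $\Ih(\Z)$ has the same cardinality, and $(-1,1)$ splits $\chi$. This proves (2).

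For each odd $m\geq3$, choose $g_m\in\GT^{\Gal}(\Z)\cap\Ih^{(m)}(\Z)$ whose class in $L_m$ is not in $E_m\otimes\Q$. These classes generate $V$ freely. Let $\Phi$ be the free group on symbols $g_m$, with the central filtration in which $g_m$ has weight $m$. This filtration is separated, and its associated graded is the free Lie ring on the $g_m$ \cite{lazard}. The homomorphism $\Phi\to\GT(\Z)^u$ is filtered and is injective on associated gradeds. So it is injective, which proves (3).
\end{proof}

We now turn to the Galois group. Let $\Gamma$ and $\Gamma_n$ be the groups attached to $\GT^{\Gal}$ by Proposition \ref{prop : tower}, and let $\rho=(\rho_p)_p$.

\begin{theo}\label{theo : Galois}
\begin{enumerate}
\item The image of $\Gal(\Qb/\Q^{\ab})$ in $\prod_p\Ih_n(\Z_p)$ is the profinite completion of $\Gamma_n$.
\item The integral elements of $\Gal(\Qb/\Q^{\ab})$ form a dense subgroup, whose image in $\GT(\Z)$ is $\Gamma$.
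\item For $m\geq3$ odd, the homomorphism $(m-1)!\,c_m$ maps $\Gamma$ onto $N_m\Z$.
\end{enumerate}
\end{theo}

\begin{proof}
The quotient of $H_p$ by $\rho_p(\Gal(\Qb/\Q^{\ab}))$ is the Galois group of an abelian extension of $\Q$ which is unramified outside $p$ and contains $\Q(\mu_{p^\infty})$. By the Kronecker-Weber theorem, this extension is $\Q(\mu_{p^\infty})$. So $\rho_p$ maps $\Gal(\Qb/\Q^{\ab})$ onto the pro-$p$ group $H_p^u$. A closed subgroup of a product of pro-$p$ groups for distinct primes is the product of its projections. Hence
\[\rho:\Gal(\Qb/\Q^{\ab})\to\prod_pH_p^u\]
is surjective, and (1) follows from Proposition \ref{prop : tower}(3).

An element of $\GT(\Z)$ that lies in $H_p^u$ for all $p$ belongs to $G^{\mot}(\Q)$, and therefore to $\Gamma$. So the subgroup of integral elements of $\Gal(\Qb/\Q^{\ab})$ is $\rho^{-1}(\Gamma)$, and it surjects onto $\Gamma$. It is dense because $\Gamma$ is dense and a surjection of profinite groups is an open map. This proves (2).

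By Theorem \ref{theo : formula} and Proposition \ref{prop : Soule}, the homomorphism $(m-1)!\,c_m$ maps $H_p^u$ onto $N_m\Z_p$. It thus maps $\Gamma$ onto a subgroup of $\Q$ whose closure in $\Q_p$ is $N_m\Z_p$ for every $p$. The only such subgroup is $N_m\Z$.
\end{proof}

\begin{exam}
We have $V_2=0$, so $\Gamma\subset\Ih^{(3)}(\Z)$. By \eqref{eq : I}, the line $V_3$ is spanned by $[\sX,[\sX,\sY]]-[\sY,[\sY,\sX]]$, on which $c_3$ takes the value $1$. Since $K_4(\Z)=0$ by \cite{rognes}, we have $N_3=2$ and $c_3(\Gamma)=\Z$. So $\GT(\Z)$ contains an element $(1,f)$ with
\[f\equiv[x,[x,y]]\,[y,[y,x]]^{-1}\pmod{\gamma_4}.\]
By Drinfeld's theorem, this $f$ does not come from $F$.
\end{exam}

\begin{rem}
The Kummer-Vandiver conjecture is equivalent to the vanishing of $K_{4k}(\Z)$ for all $k\geq1$ \cite[VI.10]{weibel}. By Theorem \ref{theo : Galois}, it holds if and only if $c_m$ takes the value $2/(m-1)!$ on $\Gamma$ for every odd $m\geq3$.
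\end{rem}

The Deligne-Drinfeld conjecture is the statement that Drinfeld's graded Lie algebra $\mathfrak{grt}_1$ over $\Q$ is free on one generator in each odd weight $m\geq3$. It is the main theorem of the preprint \cite{openai}, whose proof we have not checked.

\begin{theo}\label{theo : full}
Assume the main theorem of \cite{openai}. Then $\GT=\GT^{\mot}$, and consequently the following hold.
\begin{enumerate}
\item There is a bijection $\GT(R)\cong R^\times\times\prod_{n\geq3}R^{d_n}$, natural in $R$. In other words, $\GT$ is represented by the free binomial ring on one invertible variable and countably many ordinary variables.
\item The image $\Delta_n$ of $\GT(\Z)^u$ in $\Ih_n(\Z)$ is a torsion-free nilpotent group of Hirsch length $d_2+\cdots+d_n$, and $\GT(R)^u=\lim_n\Delta_n^R$ for every binomial ring $R$.
\item The group $\GT(\Z)^u$ is Zariski dense in $\GT_\Q^u$ and dense in $\prod_p\GT(\Z_p)^u$.
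\item For each $n$, the image of $\Gal(\Qb/\Q^{\ab})$ is open in the profinite completion of $\Delta_n$.
\end{enumerate}
\end{theo}

\begin{proof}
The graded Lie algebra of $\GT_\Q$ is isomorphic to $\mathfrak{grt}_1$ by \cite[Section 5]{drinfeld}. It contains the graded Lie algebra of $G^{\mot}$. By the assumption and Theorem \ref{theo : motivic}, both have dimension $d_n$ in weight $n$, so they are equal. It follows by induction on $n$ that $G^{\mot}$ and $\GT_\Q$ have the same image in each $\Ih_n$. Hence they are equal, and $\GT=\GT^{\mot}$ by Proposition \ref{prop : equations}.

Claims (1), (2) and (3) are now contained in Theorem \ref{theo : main}. The subgroup $\Gamma_n$ of $\Delta_n$ has the same Hirsch length, so it has finite index. Together with Theorem \ref{theo : Galois}(1), this gives (4).
\end{proof}

We make no claim about the value of the index in (4), and we have not computed the lattices of $\GT(\Z)$ beyond weight $3$.

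\section{The little disks operad in spectra}

Let $\PaB$ be the operad in groupoids of parenthesized braids. Its classifying space $B\PaB$ is weakly equivalent to $D_2$ \cite[Chapter I.6]{fresse}. We denote by $\PaB_k$ the quotient in which each automorphism group $P_n$ is replaced by $P_n/\gamma_kP_n$, and by $\PaB_k^R$ the operad obtained by replacing these quotients by their Hall completions. The group $\GT(R)$ acts on the tower $\{\PaB_k^R\}_k$, see Appendix \ref{section : comparison}.

For a subring $R$ of $\Q$, let $\Sph_R$ be the corresponding localization of the sphere spectrum, and let $\Sph_R[Y]=\Sph_R\wedge Y_+$.

\begin{lemm}\label{lemm : stable}
For $R$ a subring of $\Q$, the map of operads in spectra
\[\Sph_R[B\PaB]\to\holim_k\Sph_R[B\PaB_k^R]\]
is an equivalence.
\end{lemm}

\begin{proof}
Homotopy limits of operads are computed in each arity. In a fixed arity, let $C_k$ be the cofiber of the map to the $k$-th term. It is a connective spectrum. For $N$ finitely generated, torsion-free and nilpotent, the map $N\to N^R$ is an isomorphism on homology with coefficients in $R$. So Lemma \ref{lemm : braid homology} shows that each tower $\{H_i(C_k;\Z)\}_k$ is pro-zero. By the universal coefficient theorem and the Atiyah-Hirzebruch spectral sequence, each tower $\{\pi_iC_k\}_k$ is pro-zero. The Milnor exact sequence then gives $\holim_kC_k\simeq0$.
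\end{proof}

We deduce an action of $\GT(R)$ on $\Sph_R[D_2]$, and hence on $C_*(D_2;R)$. For $R=\Q$, this is the usual action on the rational chain operad, about which the following is known.

\begin{theo}[Tamarkin \cite{tamarkin}, Willwacher \cite{willwacher}]\label{theo : Tamarkin}
The homomorphism from $\GT(\Q)^u$ to the group of homotopy classes of automorphisms of the dg-operad $C_*(D_2;\Q)$ is injective.
\end{theo}

The references state this for the Lie algebra $\mathfrak{grt}_1$. A choice of associator identifies its completion with the Lie algebra of the pro-unipotent group $\GT(\Q)^u$.

\begin{theo}\label{theo : stable}
Let $R$ be a subring of $\Q$. An element $g$ of $\GT(R)$ acts on $H_j(D_2(n);R)$ as multiplication by $\chi(g)^j$, and the homomorphisms
\[\GT(R)\to\pi_0\Aut(\Sph_R[D_2])\quad\text{and}\quad\GT(R)\to\pi_0\Aut(C_*(D_2;R))\]
are injective. In particular:
\begin{enumerate}
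\item The operads $\Sigma^\infty_+D_2$ and $C_*(D_2;\Z)$ have uncountably many homotopy classes of automorphisms that induce the identity on homology. These include a free group of infinite rank.
\item For each integer $q\neq0$, the operad $\Sph_{\Z[1/q]}[D_2]$ has an automorphism which acts as multiplication by $q^j$ on homology in degree $j$.
\end{enumerate}
\end{theo}

\begin{proof}
The element $g$ sends each generator $x_{ij}$ of $P_n$ to a conjugate of $x_{ij}^{\chi(g)}$. It acts by ring automorphisms on $H^*(P_n;R)=\colim_kH^*((P_n/\gamma_kP_n)^R;R)$. This ring is generated in degree $1$ and is free as an $R$-module, which gives the action on homology.

The map of towers $\{\PaB_k^R\}\to\{\PaB_k^\Q\}$ is equivariant. By Lemma \ref{lemm : stable}, the rationalization of the action of $\GT(R)$ is therefore the restriction of the action of $\GT(\Q)$. Suppose that $g$ acts trivially up to homotopy on one of the two operads. Then $\chi(g)=1$ by the computation on homology, and $g=1$ by Theorem \ref{theo : Tamarkin}. The last two claims follow from Theorem \ref{theo : main}, applied with $R=\Z$ and $R=\Z[1/q]$.
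\end{proof}

\appendix

\section{The binomial homotopy type of the little disks operad}\label{section : comparison}

We prove here Proposition \ref{prop : equations}. For a space $X$, we write $\Z^X$ for its cosimplicial binomial ring of cochains, and $X^{bin}(R)$ for the derived mapping space from $\Z^X$ to $R$ in cosimplicial binomial rings, as in \cite[Section 8]{horelbinomial}.

\begin{lemm}\label{lemm : braid homology}
For all $n$ and $i$, the map $H_i(P_n;\Z)\to\{H_i(P_n/\gamma_kP_n;\Z)\}_k$ is a pro-isomorphism. Consequently $\colim_kH^*(P_n/\gamma_kP_n;\Z)\cong H^*(P_n;\Z)$.
\end{lemm}

\begin{proof}
The analogous statement for a free group is known \cite[III.6 and IV.5]{bousfieldkan}. The kernel of $P_n\to P_{n-1}$ is a free group $\Phi$, and $P_{n-1}$ acts trivially on its abelianization. By \cite{falkrandell}, the sequences
\[1\to\Phi/\gamma_k\Phi\to P_n/\gamma_kP_n\to P_{n-1}/\gamma_kP_{n-1}\to1\]
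are exact. Consider the tower of their Hochschild-Serre spectral sequences, for $k\geq2$. In rows $0$ and $1$, the coefficients are constant free abelian groups with trivial action. In the other rows they are pro-zero. By induction on $n$, the map from the spectral sequence of $P_n\to P_{n-1}$ is a pro-isomorphism on the $E^2$-page, and hence on the abutment. The statement on cohomology follows from the universal coefficient theorem.
\end{proof}

\begin{lemm}\label{lemm : nilpotent}
Let $N$ be a finitely generated torsion-free nilpotent group. Then $(BN)^{bin}(R)$ is a $K(N^R,1)$, naturally in $N$ and $R$.
\end{lemm}

\begin{proof}
By \cite[Proposition 4.2]{horelbinomial}, we have $K(\Z,m)^{bin}(R)\simeq K(R,m)$. The functor $X\mapsto X^{bin}(R)$ preserves fiber sequences of finite type with simply connected base, by the Eilenberg-Moore argument in the proof of \cite[Theorem 5.4]{horelbinomial}. By induction along a central series with infinite cyclic quotients, $(BN)^{bin}(R)$ is a $K(\pi,1)$, and $\pi$ has a central series with quotients $R$.

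An element $a$ of $N$ is a map $S^1\to BN$, so it gives a homomorphism $R\to\pi$ which we write $t\mapsto a^t$. If the $a_i$ lift generators of the quotients of the central series, then $(t_i)\mapsto a_1^{t_1}\cdots a_h^{t_h}$ is a bijection $R^h\to\pi$, natural in $R$. By the Yoneda lemma, the group law of $\pi$ and the maps induced by homomorphisms $N\to N'$ are given in these coordinates by numerical polynomials. These are determined by the case $R=\Z$, in which $\pi=N$ by \cite[Theorem 5.4]{horelbinomial}. So they are Hall's polynomials.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop : equations}]
By definition, $\GT(R)$ is the group of invertible elements in the monoid of homotopy classes of endomorphisms of $D_2^{bin}\times\Spec R$ over $\Spec R$. Here $D_2$ is viewed as a weak operad, that is, as a diagram whose values are finite products of the spaces $D_2(n)$. For $X$ and $Y$ of finite type, \cite[Proposition 8.1]{horelbinomial} and the quasi-isomorphism $\Z^X\otimes R\to R^X$ give natural equivalences
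\[\map(X^{bin}\times\Spec R,Y^{bin})\simeq\map(\Z^Y,R^X)\simeq\map(X,Y^{bin}(R)).\]
So this monoid is, as a set, the set of homotopy classes of maps of weak operads $D_2\to D_2^{bin}(R)$.

By Lemma \ref{lemm : braid homology} and the Künneth formula, we have $\Z^{B\PaB}\simeq\hocolim_k\Z^{B\PaB_k}$. Put $\PaB^R=\lim_k\PaB_k^R$. The transition maps of this tower are surjective, so Lemma \ref{lemm : nilpotent} gives
\[D_2^{bin}(R)\simeq\holim_kB\PaB_k^R\simeq B\PaB^R.\]

The rest of the argument is the one used for the profinite and Malcev completions in \cite{horelprofinite} and \cite{fresse}. Operads embed homotopically fully faithfully in weak operads, and $\PaB$ is cofibrant among operads in groupoids. So our homotopy classes are the maps of operads $\PaB\to\PaB^R$ up to natural isomorphism. By \cite[Theorem I.6.2.4]{fresse}, such a map is the data of a product, a braiding and an associator satisfying the pentagon and hexagon relations. Up to isomorphism, we may assume that the product is the standard one.

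The braiding is then $\tau^{\lambda}$, where $\tau$ is the half twist and $\lambda=1+2\mu$ for some $\mu\in R$. The associator differs from the standard one by an element $f$ of $P_3^R$. The abelianization of the pentagon relation forces $f$ to lie in $\gamma_2P_3^R=\gamma_2F^R$. The relations then become \eqref{eq : I}, \eqref{eq : II} and \eqref{eq : III}, as in \cite[Section 4]{drinfeld}.

An isomorphism between two such maps is determined by an automorphism $\tau^{2t}$ of the product, with $t\in R$. It commutes with the braiding. It conjugates $f$ by the $t$-th power of the full twist on three strands, which is central. So the homotopy classes correspond bijectively to the solutions $(\lambda,f)$.

Finally, the endomorphism attached to $(\lambda,f)$ is natural in the binomial $R$-algebra at which it is evaluated. It is therefore the extension of $\PaB\to\PaB^R$ to the Hall completion, and it acts on each $\PaB_k^R$. It multiplies the abelianization of each $P_n^R$ by $\lambda$, so it is invertible if and only if $\lambda\in R^\times$. Its restriction to $F^R\subset P_3^R$ is $\varphi_{(\lambda,f)}$. Evaluating a composite on the braiding and on the associator gives the group law of $\Ih(R)$.
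\end{proof}

\begin{thebibliography}{99}

\bibitem{adamsclarke} J.~F. Adams and F.~W. Clarke. Stable operations on complex $K$-theory. \emph{Illinois J. Math.}, 21:826--829, 1977.

\bibitem{antieau} B. Antieau. Spherical Witt vectors and integral models for spaces. arXiv:2308.07288.

\bibitem{blochkato} S. Bloch and K. Kato. $L$-functions and Tamagawa numbers of motives. In \emph{The Grothendieck Festschrift, Vol. I}. Birkhäuser, 1990.

\bibitem{bousfieldkan} A.~K. Bousfield and D.~M. Kan. \emph{Homotopy limits, completions and localizations}. Lecture Notes in Math. 304. Springer, 1972.

\bibitem{brown} F. Brown. Mixed Tate motives over $\Z$. \emph{Ann. of Math.}, 175:949--976, 2012.

\bibitem{deligne} P. Deligne. Le groupe fondamental de la droite projective moins trois points. In \emph{Galois groups over $\Q$}, MSRI Publ. 16. Springer, 1989.

\bibitem{delignegoncharov} P. Deligne and A.~B. Goncharov. Groupes fondamentaux motiviques de Tate mixte. \emph{Ann. Sci. École Norm. Sup.}, 38:1--56, 2005.

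\bibitem{drinfeld} V.~G. Drinfeld. On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\Gal(\Qb/\Q)$. \emph{Leningrad Math. J.}, 2:829--860, 1991.

\bibitem{falkrandell} M. Falk and R. Randell. The lower central series of a fiber-type arrangement. \emph{Invent. Math.}, 82:77--88, 1985.

\bibitem{fresse} B. Fresse. \emph{Homotopy of operads and Grothendieck-Teichmüller groups}. Math. Surveys Monogr. 217. Amer. Math. Soc., 2017.

\bibitem{hainmatsumoto} R. Hain and M. Matsumoto. Weighted completion of Galois groups and Galois actions on the fundamental group of $\mathbf{P}^1-\{0,1,\infty\}$. \emph{Compositio Math.}, 139:119--167, 2003.

\bibitem{hall} P. Hall. \emph{The Edmonton notes on nilpotent groups}. Queen Mary College Math. Notes, 1969.

\bibitem{horelprofinite} G. Horel. Profinite completion of operads and the Grothendieck-Teichmüller group. \emph{Adv. Math.}, 321:326--390, 2017.

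\bibitem{horelbinomial} G. Horel. Binomial rings and homotopy theory. \emph{J. Reine Angew. Math.}, 813, 2024. arXiv:2211.02349.

\bibitem{ichimurasakaguchi} H. Ichimura and K. Sakaguchi. The non-vanishing of a certain Kummer character $\chi_m$ (after C. Soulé), and some related topics. In \emph{Galois representations and arithmetic algebraic geometry}, Adv. Stud. Pure Math. 12, 1987.

\bibitem{iharaprofinite} Y. Ihara. Profinite braid groups, Galois representations and complex multiplications. \emph{Ann. of Math.}, 123:43--106, 1986.

\bibitem{iharatate} Y. Ihara. The Galois representation arising from $\mathbf{P}^1-\{0,1,\infty\}$ and Tate twists of even degree. In \emph{Galois groups over $\Q$}, MSRI Publ. 16. Springer, 1989.

\bibitem{iharaicm} Y. Ihara. Braids, Galois groups, and some arithmetic functions. In \emph{Proceedings of the International Congress of Mathematicians (Kyoto, 1990)}, pages 99--120.

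\bibitem{iharaembedding} Y. Ihara. On the embedding of $\Gal(\Qb/\Q)$ into $\widehat{\GT}$. In \emph{The Grothendieck theory of dessins d'enfants}, London Math. Soc. Lecture Note Ser. 200, 1994.

\bibitem{iharaarithmetic} Y. Ihara. Some arithmetic aspects of Galois actions in the pro-$p$ fundamental group of $\mathbf{P}^1-\{0,1,\infty\}$. In \emph{Arithmetic fundamental groups and noncommutative algebra}, Proc. Sympos. Pure Math. 70, 2002.

\bibitem{ksz} D. Kubrak, G. Shuklin and A. Zakharov. Derived binomial rings I: integral Betti cohomology of log schemes. arXiv:2308.01110.

\bibitem{kurihara} M. Kurihara. Some remarks on conjectures about cyclotomic fields and $K$-groups of $\Z$. \emph{Compositio Math.}, 81:223--236, 1992.

\bibitem{lazard} M. Lazard. Sur les groupes nilpotents et les anneaux de Lie. \emph{Ann. Sci. École Norm. Sup.}, 71:101--190, 1954.

\bibitem{nakamurawojtkowiak} H. Nakamura and Z. Wojtkowiak. On explicit formulae for $l$-adic polylogarithms. In \emph{Arithmetic fundamental groups and noncommutative algebra}, Proc. Sympos. Pure Math. 70, 2002.

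\bibitem{openai} OpenAI. The Deligne-Drinfeld conjecture. Preprint, September 2026, \url{github.com/openai/math}.

\bibitem{rognes} J. Rognes. $K_4(\Z)$ is the trivial group. \emph{Topology}, 39:267--281, 2000.

\bibitem{serre} J.-P. Serre. \emph{Local fields}. Grad. Texts in Math. 67. Springer, 1979.

\bibitem{sharifi} R. Sharifi. Relationships between conjectures on the structure of pro-$p$ Galois groups unramified outside $p$. In \emph{Arithmetic fundamental groups and noncommutative algebra}, Proc. Sympos. Pure Math. 70, 2002.

\bibitem{souleperfect} C. Soulé. Perfect forms and the Vandiver conjecture. \emph{J. Reine Angew. Math.}, 517:209--221, 1999.

\bibitem{sprangnaumann} J. Sprang and N. Naumann. Simultaneous Kummer congruences and $E_\infty$-orientations of $KO$ and $\mathrm{tmf}$. \emph{Math. Z.}, 292, 2019.

\bibitem{tamarkin} D. Tamarkin. Action of the Grothendieck-Teichmüller group on the operad of Gerstenhaber algebras. arXiv:math/0202039.

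\bibitem{weibel} C. Weibel. \emph{The $K$-book}. Grad. Stud. Math. 145. Amer. Math. Soc., 2013.

\bibitem{willwacher} T. Willwacher. M. Kontsevich's graph complex and the Grothendieck-Teichmüller Lie algebra. \emph{Invent. Math.}, 200:671--760, 2015.

\end{thebibliography}

\end{document}
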